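\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
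\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sT}{\mathsf{T}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sl}{Sl}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Spa}{Spa}

\begin{document}

\title[Singularities of Witt vector Schubert varieties]{Witt vector Schubert varieties are $\varphi$-rational for all reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a finite extension of $\Q_p$, possibly wildly ramified. We prove that every Schubert variety in every Witt vector affine flag variety of $G$ is $\varphi$-rational, so that its mod $p$ intersection complex is the shifted constant sheaf. This was conjectured by Cass and Louren\c{c}o. The proof transfers the question to a factorizable sheaf on a space of divisors. There it follows from the linear independence of the cycle classes of the graphs of Galois automorphisms.
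\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\Q_p$ with ring of integers $\O$, let $k$ be an algebraic closure of its residue field, and let $\cG$ be a parahoric model of a connected reductive $F$-group $G$. The Witt vector affine flag variety $\Fl_\cG$ is the \'etale sheaf on perfect $k$-algebras associated with
$$R\mapsto G(W_\O(R)[1/p])/\cG(W_\O(R)).$$
For $\Sl_n$ over $\Z_p$ its $k$-points are the $W(k)$-lattices of determinant one. By Zhu \cite{Zhu} and Bhatt--Scholze \cite{BS}, its Schubert varieties, the closures of the Iwahori orbits, are perfections of projective varieties. This paper is about their singularities.

A perfect variety $X$ is \emph{$\varphi$-rational} if each of its local rings $(R,\mathfrak m)$ has local cohomology only in the top degree, and this is a simple module over $R$ and the Frobenius $\varphi$. For connected $X$ it is equivalent to ask that $\F_p[\dim X]$ be a simple perverse sheaf (\cite[Theorem 1.1]{CL}, see also \cite{BBLSZ}). It also means that the finite type models of $X$ have $F$-nilpotent singularities \cite{CL}.

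\begin{thm}\label{thmIntro}
For all $p$, $F$, $G$ and $\cG$, every Schubert variety in $\Fl_\cG$ is $\varphi$-rational.
\end{thm}

This is the conjecture of Cass and Louren\c{c}o \cite[\S1.3]{CL} for $p$-adic fields. It identifies the simple equivariant perverse $\F_p$-sheaves on $\Fl_\cG$, and it has the following consequence.

\begin{cor}\label{corIntro}
Assume that $\cG$ is special over the maximal unramified extension of $F$. Then $\IC_\lambda*\IC_\mu\simeq\IC_{\lambda+\mu}$ with $\F_p$-coefficients, for all dominant $\lambda,\mu$. In particular, convolution preserves $L^+\cG$-equivariant perverse $\F_p$-sheaves.
\end{cor}

Over $k((z))$ such statements are proved by Frobenius splitting of Demazure resolutions, see Cass \cite{Cass} and Fakhruddin--Haines--Louren\c{c}o--Richarz \cite{FHLR}. The closest earlier result in mixed characteristic is in \cite{CL}. It covers the Schubert varieties on which the parahoric group acts through its reduction modulo $p$. Beyond this range the successive stages of a Demazure resolution differ by Frobenius twists, and these destroy the positivity which that method needs. Such twists already appear in Kreidl's varieties of lattices over the graded ring of the Witt vectors \cite{Kreidl}.

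We do not choose finite type models. Instead we express the obstruction to $\varphi$-rationality through a mixed characteristic version of the Zastava spaces of \cite{FM,BFGM}. These live over a space of divisors whose generic points are untilts of characteristic zero. The fibers there carry Tate classes which have no counterpart in characteristic $p$, and each such class could produce a counterexample. We exclude this by showing that, for a finite Galois extension $E/F$, no nonzero combination of the graphs of elements of $\Gal(E/F)$ has a cycle class extending over the special point of $\operatorname{Spd}\O_E\times\operatorname{Spd}\O_E$. When $G$ is ramified, these graphs are also the loci where Galois conjugate roots interact.

Several ideas come from other settings. Lemma \ref{lemVerma} is a mod $p$ form of Verma's theorem on standard objects, compare \cite{BBM}. Convolution with long translations is used as for the Wakimoto sheaves of \cite{AB}. The spaces $\cZ_\mu$ imitate the generalized slices of \cite{BFN}, and Lemma \ref{lemFiltration} is modelled on the factorizable sheaves of \cite{BFS}. Lemma \ref{lemPurity} is close to the smoothness theorem \cite[Theorem 4.5.1]{ALM}; we prove it with the operator $\psi$, as in \cite{Herr,CC}.

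In section \ref{secFlag} we reduce Theorem \ref{thmIntro} to the vanishing of one family of Hom-groups. Section \ref{secDiv} contains the results on cycle classes, and section \ref{secPerv} uses them to set up perverse sheaves on spaces of divisors. In section \ref{secZastava} we embed the Hom-groups into the local cohomology of a complex $\cK_\beta$. The last section determines enough of the structure of $\cK_\beta$ to show that this local cohomology is zero.

\section{The affine flag variety and its standard sheaves}\label{secFlag}

\subsection{Notation}
From now on $F$ denotes the completed maximal unramified extension of the given field, and $\pi$ is a uniformizer. Every Schubert variety is isomorphic to one for the simply connected cover of the derived group (\cite[\S1.4]{Zhu}, \cite[\S3]{AGLR}). Its preimage in the Iwahori flag variety $\Fl$ is a Schubert variety, smooth over it with connected fibers. By (P2) below we may therefore assume that $G$ is simply connected, and work on $\Fl$.

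The group $G$ is quasi-split. Fix a Borel subgroup $B=TU$ with opposite radical $U^-$. Then $T=\prod_i\Res_{F_i/F}\Gm$, where $i$ runs over the Galois orbits of simple roots. The classes $\alpha_i$ of uniformizers of the $F_i$ form a basis of $T(F)/T(\O)$. For $\beta=\sum\beta_i\alpha_i$ put $|\beta|=\sum\beta_i$. Let $\cG$ now be the parahoric model at a special vertex of the apartment of $T$, and let $I\subset L^+\cG$ be the Iwahori subgroup given by $B$. The Iwahori--Weyl group $W$ is the affine Weyl group of a reduced root system with simple coroots $\alpha_i$. Let $W_0$ be the finite Weyl group, $w_0$ its longest element, and $\circ$ the Demazure product, so that $s\circ u=\max(u,su)$ for a simple reflection $s$.

For dominant $\mu$ choose $t_\mu\in T(F)$ of class $-\mu$, and put
$$t'_\mu=w_0t_\mu w_0^{-1},\qquad n_\mu=w_0t_\mu .$$
The $n_\mu$ are the longest elements of the $W_0$-double cosets. We have $\ell(n_\mu)=\ell(w_0)+2|\mu|$, and $n_\lambda\le n_\mu$ if and only if $\lambda\le\mu$. Moreover $t'_\nu n_\mu t_{\nu'}=n_{\mu+\nu+\nu'}$, with lengths adding. If $\nu,\nu'$ are regular, every product $t'_\nu\circ u\circ t_{\nu'}$ is of the form $n_\mu$, because all finite simple reflections shorten it on both sides.

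\subsection{Standard sheaves}
We use the following facts on constructible perverse $\F_p$-sheaves on $k$-varieties, see \cite[\S\S2--4]{Cass} and \cite[Lemma 5.2, Theorem 5.3]{BBLSZ}. They are insensitive to perfection. All functors in this paper are derived, and $\F_Z$ is the constant sheaf $\F_p$ on a locally closed subset $Z$, extended by zero.
\begin{enumerate}
\item[(P1)] Perverse sheaves have finite length. On a smooth connected variety of dimension $d$, the sheaf $\F_p[d]$ is simple.
\item[(P2)] Shifted pullback along a smooth surjection with geometrically connected fibers is t-exact. On perverse sheaves it is fully faithful and preserves simple objects.
\item[(P3)] If $f$ is affine, then $f_!$ is t-exact.
\end{enumerate}
For the cell $C_w\subset\Fl$ put
$$\Delta_w=\F_{C_w}[\ell(w)],\qquad M_w=\F_{\overline{C}_w}[\ell(w)].$$
The sheaf $\Delta_w$ is perverse. Its only simple quotient is the intermediate extension $L_w$, and the $L_w$ are the simple $I$-equivariant perverse sheaves. We must show that $M_w=L_w$.

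Define additive functions $\phi_z$ on equivariant complexes by $\phi_z(\Delta_u)=1$ if $u\ge z$, and $\phi_z(\Delta_u)=0$ otherwise. The M\"obius function of the Bruhat order is $(-1)^{\ell(w)-\ell(u)}$ \cite{Verma}. Hence $\phi_z(M_w)=\delta_{zw}$, and $[\Delta_w]=\sum_{u\le w}[M_u]$ in the Grothendieck group.

\begin{lem}\label{lemVerma}
(1) Convolution with $\Delta_x$ on either side is t-exact, and $\Delta_x*\Delta_y\simeq\Delta_{x\circ y}$.

(2) For $v\le w$ the space $\Hom(\Delta_v,\Delta_w)$ has dimension one, and its nonzero elements are injective.
\end{lem}

\begin{proof}
Convolution with $\Delta_s$ is a shifted pullback along an $\A^1$-bundle followed by $f_!$ along another one, so it is t-exact. Since $R\Gamma_c(\A^1,\F_p)=0$ and $R\Gamma_c(\Gm,\F_p)=\F_p[-1]$, we have $\Delta_s*\Delta_s=\Delta_s$. This gives (1).

If $vs<v$, then $M_v$ and $L_v$ are pulled back along the $\PP^1$-bundle $h:\Fl\to\Fl_s$. The formula for $[\Delta_w]$ therefore shows that $L_e$ has multiplicity one in $\Delta_w$. Write $L_v=h^*L[1]$. Then $\Hom(L_v,\Delta_w)=\Hom(L[1],h_*\Delta_w)=0$, because $h_*\Delta_w$ is perverse by (P3). So the socle of $\Delta_w$ is $L_e$. Consequently a nonzero map $\Delta_v\to\Delta_w$ is injective and is determined by its restriction to the socle. Such a map is obtained by convolving identities and injections $\Delta_e\to\Delta_s$ along a reduced word for $w$.
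\end{proof}

We have $s\circ u\ge z$ if and only if $u\ge\min(z,sz)$, and similarly on the right. So for given $x,y,z$ the set of $u$ with $x\circ u\circ y\ge z$ has the form $\{u\ge z'\}$, and
\begin{equation}\label{eqnPhi}
\phi_z(\Delta_x*\cF*\Delta_y)=\phi_{z'}(\cF).
\end{equation}
If $z=xvy$ with lengths adding, then $z'=v$.

\subsection{Reduction to a vanishing theorem}
For regular dominant $\nu,\nu'$ with sum $\mu$ put
$$Q=Q_{\nu,\nu'}=\Delta_{t'_\nu}*M_{w_0}*\Delta_{t_{\nu'}}.$$
As $\overline C_{w_0}$ is smooth, $M_{w_0}$ is a simple quotient of $\Delta_{w_0}$. So $Q$ is a perverse quotient of $\Delta_{n_\mu}$, and it agrees with $\Delta_{n_\mu}$ on $C_{n_\mu}$.

\begin{lem}\label{lemQ}
Let $\lambda<\mu$ be dominant. Then $\phi_{n_\lambda}(Q)=0$, and every composite $\Delta_{n_\lambda}\to\Delta_{n_\mu}\to Q$ is zero.
\end{lem}

\begin{proof}
Choose $i$ with $\lambda\le\mu-\alpha_i$, and let $z=t'_\nu\circ(w_0s_i)\circ t_{\nu'}$. We claim that $z\ge n_{\mu-\alpha_i}$. This concerns only $W$, so it can be checked for a split group. In the $i$-th copy of $\Sl_2$ take
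$$g=\begin{pmatrix}\pi&1\\-1&0\end{pmatrix}
=\begin{pmatrix}1&0\\-\pi^{-1}&1\end{pmatrix}\begin{pmatrix}\pi&0\\0&\pi^{-1}\end{pmatrix}\begin{pmatrix}1&\pi^{-1}\\0&1\end{pmatrix}.$$
Then $w_0g\in Iw_0s_iI$ and $t'_\nu w_0gt_{\nu'}\in In_{\mu-\alpha_i}I$, which proves the claim.

Now \eqref{eqnPhi} gives $\phi_{n_\lambda}(Q)=\phi_{z'}(M_{w_0})$ with $z'\le w_0s_i$, and this is zero. By Lemma \ref{lemVerma} every map $\Delta_{n_\lambda}\to\Delta_{n_\mu}$ factors through the map $\Delta_z\to\Delta_{n_\mu}$ induced by $\Delta_{w_0s_i}\to\Delta_{w_0}$. The latter map vanishes in $M_{w_0}$.
\end{proof}

\begin{thm}\label{thmVanishing}
$\Hom(\Delta_{n_\lambda},Q_{\nu,\nu'})=0$ for all dominant $\lambda\neq\nu+\nu'$.
\end{thm}

The proof occupies the remaining sections. We first deduce the results of the introduction. Recall a standard fact \cite[1.3.14]{BBD}. Suppose that some objects of a triangulated category have endomorphism ring $\F_p$, no negative extensions, and no nonzero maps between distinct ones. Then they are the simple objects of a bounded t-structure, with heart of finite length, on the triangulated subcategory that they generate.

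\begin{proof}[Proof of Theorem \ref{thmIntro}]
We first show that $\phi_v(\cF)\ge0$ for all $v$ and all equivariant perverse $\cF$. Choose $x,y\in W_0$ such that $xvy=n_\kappa$, with lengths adding. For regular dominant $\nu$ put $\theta=\kappa+2\nu$ and
$$\cF'=\Delta_{t'_\nu}*\Delta_x*\cF*\Delta_y*\Delta_{t_\nu}.$$
Then $\cF'$ is perverse and $\phi_v(\cF)=\phi_{n_\theta}(\cF')$. Moreover $\cF'$ is built from shifts of sheaves $\Delta_{n_\mu}$ with $\mu\le\mu_0+2\nu$, where $\mu_0$ does not depend on $\nu$.

Restrict to the open union of the cells $C_z$ with $z\ge n_\theta$. Only the range $\theta\le\mu\le\mu_0+2\nu$ remains. If $\nu$ is sufficiently regular, each such $\mu$ is a sum of two regular dominant elements, and we choose a corresponding sheaf $Q_\mu$. On our open set the $Q_\mu$ generate the same category as the $\Delta_{n_\mu}$. By Theorem \ref{thmVanishing} the fact just recalled applies to them. Being perverse, $\cF'$ is thus an iterated extension of the $Q_\mu$ on this set. Lemma \ref{lemQ} gives $\phi_{n_\theta}(\cF')\ge0$.

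Now let $w=us>u$, and assume by induction that $M_u=L_u$. Since $R\Gamma(\PP^1,\F_p)=\F_p$, we have $M_u*M_s=M_w$. So there is a triangle
$$M_u\to M_u*\Delta_s\to M_w .$$
The kernel ${}^pH^{-1}M_w$ of the first map is pulled back from $\Fl_s$, and the simple sheaf $M_u$ is not. Hence the kernel is zero and $M_w$ is perverse. If $L_v$ with $v<w$ were a composition factor, we would get $0=\phi_v(M_w)\ge\phi_v(L_v)=1$. Thus $M_w=L_w$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corIntro}]
For any $G$, the equality $R\Gamma(\PP^1,\F_p)=\F_p$ gives $\F_{\overline C_x}*\F_{\overline C_y}=\F_{\overline C_{x\circ y}}$. We have $n_\lambda\circ n_\mu=n_{\lambda+\mu}$ and $R\Gamma(L^+\cG/I,\F_p)=\F_p$. So on $\Fl_\cG$ the constant sheaves on the Schubert varieties of $\lambda$ and $\mu$ convolve to the one for $\lambda+\mu$. The dimensions add, and Theorem \ref{thmIntro} applies.
\end{proof}

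\section{Divisors and cycle classes}\label{secDiv}

\subsection{Sheaves}
We use the arc-topology of \cite{Sch} on Banach $k$-algebras, where $k$ has the trivial norm, and call its sheaves of sets \emph{spaces}. The spectra $\mathrm M(R)$ of perfectoid $k$-algebras $R$ with a power-multiplicative norm form a basis, and $R\Gamma(\mathrm M(R),\F_p)$ is the complex $\varphi-1:R\to R$. We write $\varpi$ for a pseudo-uniformizer of $R$, and $\bar R=R^\circ/R^{\circ\circ}$. A qcqs space is called \emph{compact}.

All our spaces are increasing unions of open subspaces of compact spaces. All our complexes of $\F_p$-sheaves are bounded below and finitary. For these, isomorphisms are detected at geometric points, and direct images along qcqs maps are finitary and commute with every base change \cite[\S4]{Sch}. This gives functors $f_!$ with base change, composition and excision. The projection formula holds for complexes which are constant over each geometric point.

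A qcqs perfect $k$-scheme $X$ defines a compact space $X^\beth:R\mapsto X(R^\circ)$, and $R\Gamma(X^\beth,\cF)=R\Gamma(X,\cF)$ for constructible $\cF$. Indeed, for $\cF=\F_p$ and affine $X$ with ring $A$ this follows from Artin--Schreier theory, as the cover $A\to A((t^{1/p^\infty}))$ has a bounded $A$-linear retraction. In general one resolves $\cF$ by finite direct images of constant sheaves. For a finitely presented closed $Z\subset X$, the tube $]Z[$ is the complement of $(X\setminus Z)^\beth$ in $X^\beth$. Therefore
\begin{equation}\label{eqnTube}
R\Gamma_c(\,]Z[\,,\cF)=R\Gamma_Z(X,\cF).
\end{equation}

\subsection{Spaces of divisors}
Let $E/F$ be finite. An element of $W_{\O_E}(R^\circ)$ is \emph{primitive of degree $n$} if its image in $W_{\O_E}(\bar R)$ is $\pi_E^n$ times a unit. The ideals generated by such elements form the space $\Div^n_E$ of \cite[\S VI.1]{FS}. It is the $n$-th symmetric power of $D_E=\Div_E^1$, which parametrizes untilts over $\O_E$. We denote by $0\in D_E$ the untilt of characteristic $p$, by $D_E^\times$ its complement, and also by $0$ the origin of any product of such spaces.

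From now on $E/F$ is a fixed finite Galois extension which splits $G$ and contains $\zeta_p$. The \emph{hyperplanes} in $D_E^n$ are the loci $x_a=0$ and $x_a=\sigma x_b$, for $a\ne b$ and $\sigma\in\Gal(E/F)$. Their intersections, including $D_E^n$ itself, are the \emph{flats}. A flat is isomorphic to some $D_E^d$, and $d$ is its dimension. Let $\Sigma\subset D_E^n$ be the locus where all coordinates have the same image in $D_F$. It is a finite union of lines which meet only at $0$.

\begin{prop}\label{propLocal}
(1) $R\Gamma(D_E^n,\F_p)=\F_p$ and $R\Gamma_0(D_E^n,\F_p)=R\Gamma_c(D_E^n,\F_p)$.

(2) Let $X$ be a space, let $E_1,\dots,E_r$ be finite over $F$ with $r\ge1$, and let $s$ be a section of $X'=X\times\prod D_{E_a}\to X$. Then $H^m_s(X',\F_p)=0$ for $m\le r$.

(3) $H^n_\Sigma(D_E^n,\F_p)=0$ for $n\ge2$.
\end{prop}

\begin{proof}[Proof of (1) and (2)]
The function $\rho=\max_a|\pi(x_a)|$ is a proper map to $[0,1)$. The preimage of a compact interval in $(0,1)$ and the preimage of one of its points have hypercovers by the same perfectoid rings, only the norms being different. So $\rho_*\F_p$ is constant on $(0,1)$. Its stalk at $0$ is $\F_p$, and (1) follows.

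For (2), cover each $D_{E_a}$ by the space of generators $[z]+\pi_{E_a}w$, with $|z|<1$ and $w$ a unit. Every term of the \v{C}ech nerve is an open polydisc in the $z_a$ over some base $Y$. The section pulls back to $\prod Z_a$, where $Z_a\subset\PP^1_Y$ is proper over $Y$, misses $\infty$, and has profinite sets of classical points as geometric fibers. We compute $R\Gamma_{\prod Z_a}((\PP^1_Y)^r,\F_p)$ by Mayer--Vietoris. In characteristic $p$ a factor $\PP^1$ does not change the cohomology, and the sections $\infty$ split the resulting cube. So we get the reduced summand of $R\Gamma(\prod(\PP^1_Y\setminus Z_a),\F_p)[-r]$. This summand vanishes in degrees $\le r$, because the geometric fibers of $\PP^1_Y\setminus Z_a$ are connected.
\end{proof}

For (3) we need purity in characteristic zero.

\begin{lem}\label{lemPurity}
Let $x\in D_E^\times(R)$, and let $s=(x,\dots,x)$. Locally on $\mathrm M(R)$, and compatibly with base change,
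$$R\Gamma_s(\mathrm M(R)\times D_E^r,\F_p)\simeq R\Gamma(\mathrm M(R),\F_p)[-2r].$$
For $r=1$ the Kummer class of an equation of $x$ is a generator.
\end{lem}

\begin{proof}
For the first assertion, \'etale excision allows us to replace $E$ by $W(k)[1/p,\zeta_{p^2}]$. Then $D_E^\times$ is the quotient of the perfected punctured disc $0<|y-1|<1$ by $\Gamma=1+p^2\Z_p$, acting by $y\mapsto y^\gamma$. Lift $x$ to $\epsilon=1+\varpi$. Let $V=\{|y-1|=|\varpi|\}$, and let $U_n\subset V$ be the finite union of the open discs of radius $|\varpi|^{p^n}$ about the points $\epsilon^\gamma$. \'Etale cohomology ignores perfection, so we use the usual rings of functions, and put
$$P_n=\bigl(\O(V\setminus U_n)/\O(V)\bigr)^{\widehat\otimes_R\, r}.$$
Then $R\Gamma_s[r]$ is the derived limit of the complexes $R\Gamma(\Gamma^r,[\varphi-1:P_n\to P_n])$.

We have $P_n=\bigoplus y^b\varphi(P_n)$, with $b\in\{0,\dots,p-1\}^r$. Let $\psi$ be the left inverse of $\varphi$ which kills the summands with $b\neq0$. Suppose that $b_a\ne0$, and take $\gamma=1+p^N$ in the $a$-th factor. On the summand of $b$, the operator $\gamma-1$ corresponds to
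$$(y_a^{b_ap^{N-1}}-1)+y_a^{b_ap^{N-1}}(\gamma-1)$$
on $P_n$. The first term is a unit of absolute value $|\varpi|^{p^{N-1}}$, and the second has norm at most $|\varpi|^{p^N-p^n}$. For $N\gg n$ the sum is invertible. So $\ker\psi$ has no $\Gamma^r$-cohomology, and we may replace $\varphi-1$ by $1-\psi$.

Multiplication by $\prod dy_a/y_a$ turns $\psi$ into the Cartier operator. On each polydisc of $U_n^r$ choose coordinates $z$ of radius one. A polar part is then a series $\sum_{m\in\mathbb N^r}c_mz^{-m}dz/z$, and $\psi$ replaces $c_m$ by $c_{pm}^{1/p}$. Let $P_n^0$ be the subspace on which all residues $c_0$ vanish. The maps $P_{n+1}^0\to P_n^0$ contract the supremum norm by a fixed factor, so the balls of radius $2$ have derived limit zero. These balls are stable under $\psi$, and $\psi$ is locally nilpotent on the quotients. Thus the $P_n^0$ contribute nothing.

The residues contribute the limit of $R\Gamma(\mathrm M(R),\F_p)\otimes R\Gamma(\Gamma^r,\F_p[\pi_0U_n^r])$. The second factor is the cohomology of a shrinking sequence of open subgroups of $\Gamma^r$, with corestriction as transition maps. Only one line in degree $r$ survives, which proves the first assertion.

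For the second, let $R$ be an algebraically closed field, and take an equation $\xi=\pi_E-[c]$ of $x$. Over $0<|\xi|\le\varepsilon$, the torsor of compatible $p$-power roots of $\xi$ is a punctured perfectoid disc, mapped to $D_E$ by $z\mapsto(\pi_E-[c]-[z])$. It is connected. So the Kummer class is nonzero on every punctured neighborhood of $x$.
\end{proof}

\begin{proof}[Proof of (3)]
By (2) the group injects into the cohomology with supports in $\Sigma\setminus0$. For $n\ge3$ this is zero by Lemma \ref{lemPurity}, since $n<2(n-1)$.

Let $n=2$. By (1) a class is a $\Z/p$-torsor $u$ on $D_E^2\setminus\Sigma$. By the lemma it is determined by its residues $n_\sigma\in\F_p$ along the graphs of the $\sigma\in\Gal(E/F)$. We put $N=\sum n_\sigma\sigma$ and show that $N=0$.

Let $C$ be an algebraically closed perfectoid field over $k$, let $A=W_{\O_E}(\O_C)$, and let $\cY=\cY_{[0,\infty]}$ be the analytic locus of $\Spa A$, with $\pi_E=0$ at the end $0$. Let $\xi\in A$ be primitive of degree one and prime to $\pi_E$. Then $\xi$ and the tautological untilt map $\cY$ to $D_E^2$, for any continuous normalization of its norms. The pullback of $u$ has the same residues as the Kummer torsor of $f=\prod\sigma(\xi)^{n_\sigma}$. So their difference is a $\mu_p$-torsor on $\cY_{(0,\infty]}$, that is, a line bundle $\mathcal L$ with a trivialization of $\mathcal L^p$.

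The torsor $u$ is trivial on some $\cY_{[0,\varepsilon]}$. Hence $\mathcal L$ has a generator on $\cY_{(0,\varepsilon]}$ whose $p$-th power is $f^{\pm1}$. We use this generator to extend $\mathcal L$ to $\cY$. By Kedlaya's theorem, $\O(\cY)=A$ and vector bundles on $\cY$ are free (\cite{Ked}, \cite[Theorem 14.2.1]{SW}; the ramified case follows by restriction of scalars). The $p$-th power of a global generator of $\mathcal L$ is then a unit of $A$. Near $\pi_E=0$ it equals $f^{\pm1}$ times the $p$-th power of a unit. Therefore
\begin{equation}\label{eqnPower}
\textstyle\prod_\sigma\sigma(\xi)^{n_\sigma}\in A^\times\cdot\bigl(W_{\O_E}(C)^\times\bigr)^p .
\end{equation}

Suppose that $N\ne0$. We claim that $N$ acts nontrivially on $\O_E^\times/p$. Write $E^\times/p=H^1(F,V_0)$ with $V_0=\operatorname{Ind}_E^F\mu_p$, and let $V_1=NV_0\neq0$. As $F$ has cohomological dimension one, $H^1(F,V_0)\to H^1(F,V_1)$ is onto. The map $H^1(F,V_1)\to H^1(F,V_0)$ has finite kernel. The group $H^1(F,V_1)$ is infinite: by Tate's Euler characteristic formula, its analogue over a subfield $F_0\subset F$ of large finite degree has dimension at least $[F_0:\Q_p]$, and restriction to $F$ has a kernel of bounded dimension. So $N$ has infinite image on $E^\times/p$, and the claim follows.

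The quotient of the perfect group $R\mapsto W_{\O_E}(R)^\times$ by $p$-th powers is a perfect vector group with $k$-points $\O_E^\times/p$. So there is a homomorphism $l$ from it to $\mathbb G_a$ with $l\circ N\neq0$. Then $l\circ N$ is surjective on $C$-points, and it factors through reduction modulo some $\pi_E^m$. By \eqref{eqnPower} it maps every $\xi$ as above into $\O_C$.

Finally, let $v=\sum[v_j]\pi_E^j$ be any unit of $W_{\O_E}(C)$. For small $c\neq0$ the element $\sum_{j<m}[cv_j]\pi_E^j+\pi_E^m$ is primitive of degree $m$, and it has the same image as $v$ under $l\circ N$. It is a product of primitive elements of degree one \cite[\S2.4]{FF}. Thus $l\circ N$ takes all its values in $\O_C$, a contradiction.
\end{proof}

\section{Perverse sheaves on spaces of divisors}\label{secPerv}

Let $\sT(D_E^n)$ be the triangulated category generated by the sheaves $\F_X$, for flats $X$. We have $\Hom(\F_X,\F_{X'}[m])=H^m_{X\cap X'}(X',\F_p)$. By Proposition \ref{propLocal}(1),(2) the objects $\F_X[\dim X]$ are therefore the simple objects of a t-structure, which we call perverse.

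A complex lies in perverse degrees $\le0$ exactly when its restriction to each open stratum of dimension $d$ lies in degrees $\le-d$. If $j$ is the inclusion of the complement of a union of hyperplanes, then $j_!j^*$ is t-exact, as one checks on simple objects, one hyperplane at a time. In particular $\F_Z[n-1]$ is perverse for every union $Z$ of hyperplanes.

A \emph{configuration space} $S$ is a product of spaces $\Div^m_{E'}$ with $F\subset E'\subset E$. It has a natural cover $q:\tilde S=D_E^n\to S$, whose fibers are the orbits of a finite group. Let $\sT(S)$ consist of the complexes $\cF$ with $q^*\cF\in\sT(\tilde S)$. We only consider closed subsets of $S$ whose preimage is a union of flats. Such a subset is a \emph{hypersurface} if its preimage is a union of hyperplanes. The image of $\Sigma$ is again called $\Sigma$. Two divisors are \emph{disjoint} if the images of their supports in $D_F$ are disjoint.

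\begin{lem}\label{lemT}
There is a t-structure on $\sT(S)$ for which $q^*$ is t-exact. The following functors are t-exact: external products, $j_!j^*$ for the complement of a hypersurface, pullback along addition of divisors, and pushforward along addition maps and diagonal embeddings. For $\cF\in\sT(S)$ we have $R\Gamma(S,\cF)=\cF_0$ and $R\Gamma_c(S,\cF)=R\Gamma_0(S,\cF)$.
\end{lem}

\begin{proof}
As $q$ is a cover, $q^*$ is comonadic. So the t-structure descends once $q^*q_*$ preserves $\sT(\tilde S)$ and is t-exact. By base change we need $\F_{X\times_S\tilde S}[\dim X]$ to be perverse for each flat $X$. Build this fiber product by choosing the points of the divisor one at a time. Over a flat $X_1$ of one stage, the next stage is a union of hyperplanes in $X_1\times D_E$. Perversity follows by induction.

The first three functors are t-exact by construction. For a pushforward, the base change to $\tilde S$ is a finite union of flats, so $\sT$ is preserved. The pushforward is right t-exact by the stalk condition, and left t-exact because its left adjoint is right t-exact. The last assertion follows from Proposition \ref{propLocal}(1) by descent.
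\end{proof}

A complex on the complement of a hypersurface is called perverse if its extension by zero is. For perverse $\cP$, the group $H^0_0(\cP)=\Hom(\F_0,\cP)$ detects the subobjects supported at the origin.

\begin{lem}\label{lemSub}
The largest subobject and the largest quotient of a perverse sheaf $\cN$ supported on a closed subset $Z$ commute with restriction to the complement of a hypersurface, with pullback along an addition map over the disjoint locus, and with external product by a perverse sheaf $\cP$.
\end{lem}

\begin{proof}
The largest quotient is ${}^pH^0(\cN\otimes\F_Z)$, which commutes with all three. For subobjects, assume that $\cN$ has none supported on $Z$. The first two operations are pullbacks along \'etale maps $f$, and $f^*$ has the t-exact left adjoint $f_!$. This settles them.

Any $\cP$ embeds into $q_*q^*\cP$, so in the third case we may take $\cP=\F_X[d]$ on a flat $X$ of dimension $d$. On the cover, all composition factors of $\cN\boxtimes\cP$ then belong to flats $X_1\times X$. So restriction to $0\in X$, shifted by $[-d]$, is exact and faithful on its subquotients. A subobject supported on $Z\times X$ would thus give a subobject of $\cN$ supported on $Z$.
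\end{proof}

\begin{lem}\label{lemSigma}
Let $\cV$ and $\cP$ be perverse sheaves on configuration spaces of positive dimension, with $\cV$ supported on $\Sigma$. Then $H^{-1}_\Sigma(\cV\boxtimes\cP)=0$. If $H^0_0(\cP)=0$, then also $H^0_\Sigma(\cV\boxtimes\cP)=0$.
\end{lem}

\begin{proof}
We have $H^{-1}_\Sigma=\Hom(\F_\Sigma[1],-)$. On the cover, every nonzero quotient of the perverse sheaf $\F_\Sigma[1]$ has a line of $\Sigma$ among its composition factors. Such a line is not a product of two flats, whence the first assertion.

For the second we may assume that $\cV$ is simple. If $\cV=\F_0$, the group is $H^0_0(\cP)$. Otherwise $\cV$ embeds into $q_*\F_X[1]$ for a line $X$ of $\Sigma$. The cokernel of $\cV\boxtimes\cP\to q_*(\F_X[1]\boxtimes q^*\cP)$ is an extension of two external products, so its $H^{-1}_\Sigma$ vanishes. It remains to see that $H^{1+\dim X'}_\Sigma(\F_{X\times X'})=0$ for every flat $X'$. This is Proposition \ref{propLocal}(2) if $X'$ lies in a coordinate hyperplane, and Proposition \ref{propLocal}(3) if it does not.
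\end{proof}

\section{Zastava spaces}\label{secZastava}

\subsection{Definition and contraction maps}
Let $\cU^-,\mathcal B,\cU$ be the closures of $U^-,B,U$ in $\cG$. By \cite{BT}, $\cU^-\times\mathcal B$ is open in $\cG$, and $\cU^-$ and $\cU$ are iterated extensions of vector groups. The maps $f_i(u^-tu)=t_i$ are regular on this open set and on $G$. By normality they extend to $f_i:\cG\to\Res_{\O_{F_i}/\O}\A^1$. The complement of the open set has pure codimension one, so it is the locus where some $f_i$ is not invertible.

For dominant $\mu$ put
$$H=L^+\cU^-\times L^+\mathcal B,\qquad X_\mu^\circ=L^+\cU^-\,t_\mu\,L^+\mathcal B\simeq H,$$
and let $X_\mu\subset LG$ be the closure of $X_\mu^\circ$. Under $g\mapsto w_0gI$ these are the preimages of $C_{n_\mu}$ and $\overline C_{n_\mu}$. In this way we view equivariant complexes on $\overline C_{n_\mu}$ as complexes on $X_\mu$.

Fix $\beta\ge0$, and let $S_\beta=\prod_i\Div_{F_i}^{\beta_i}$. For an $R$-point $(\xi_i)$ of $S_\beta$ put $\xi=\pi\prod N_{F_i/F}(\xi_i)$. Let $\B$ be the $\xi$-adic completion of $W_\O(R^\circ)[1/[\varpi]]$. Its $\pi$-adic completion is $W_\O(R)$.

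\begin{defn}
The space $\cZ_\mu\to S_\beta$ parametrizes the $g\in G(\B[1/\pi])$ with image in $X_\mu(R)$ such that $f_i(g)/f_i(t_\mu)$ generates the ideal $(\xi_i)$ of $\B\otimes_\O\O_{F_i}$ for all $i$, modulo $\cU^-(\B)\times\mathcal B(\B)$. The \emph{Zastava space} is $\mathrm{pr}:\cZ_0\to S_\beta$. We put
$$\cK_\beta=\mathrm{pr}_!\F_p[2|\beta|],\qquad\cJ_\beta=j_!j^*\cK_\beta,$$
where $j$ is the inclusion of the divisors not containing $0$.
\end{defn}

Write $g=u^-\tau u$ over $\B[1/\xi]$. A point of $\cZ_\mu$ is determined by its divisor and the cosets of $u^-$ and $u$, whose coordinates have bounded poles along $\xi$. So $\cZ_\mu$ is closed in an iterated torsor under groups $\B/\xi^M$. These groups are increasing unions of the compact groups $[\varpi]^{-c}W_\O(R^\circ)/\xi^M$. Thus $\cZ_\mu$ is a space of the kind allowed in section \ref{secDiv}.

Equivariant complexes on $X_\mu$ pull back to $\cZ_\mu$. For dominant $\nu,\nu'$ consider
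$$\sigma_{\nu,\nu'}:\cZ_\mu\to\cZ_{\mu+\nu+\nu'},\qquad g\mapsto t_\nu gt_{\nu'}.$$
The fiber over $g'$ consists of the cosets $h_1\in t_\nu\cU^-(\B)t_\nu^{-1}\backslash\cU^-(\B)$ and $h_2\in\cU(\B)/t_{\nu'}^{-1}\cU(\B)t_{\nu'}$ with $t_\nu^{-1}h_1g'h_2t_{\nu'}^{-1}\in X_\mu$. These cosets depend only on $\B$ modulo a power of $\pi$. So $\sigma_{\nu,\nu'}$ is a base change of the algebraic convolution morphism. By GAGA,
\begin{equation}\label{eqnConv}
(\sigma_{\nu,\nu'})_!\cF\,[2|\nu+\nu'|]=\Delta_{t'_\nu}*\cF*\Delta_{t_{\nu'}}.
\end{equation}
Fix a regular dominant cocharacter $\eta$ of the maximal split torus of $T$, take $t_{m\eta}=\eta(\pi)^{-m}$, and write $\sigma_m=\sigma_{m\eta,m\eta}$.

\begin{lem}\label{lemTube}
Let $\lambda=\mu-\beta$ be dominant. The tube of $X_\lambda^\circ$ in $X_\mu$ is an $H^\beth$-torsor over an open subspace $\cX_\mu\subset\cZ_\mu$. The subspaces $\sigma_m^{-1}(\cX_{\mu+2m\eta})$ increase with $m$ and exhaust $\cZ_\mu$.
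\end{lem}

\begin{proof}
Call an element of $W_\O(R^\circ)[1/\xi]$ \emph{small} if it maps to zero in $W_\O(\bar R)[1/\pi]$. Let $\cX_\mu$ be the locus where $u^-$ and $u$ can be chosen with small coordinates. Their cosets depend only on the coordinates modulo $\xi^M$, for some large $M$. In $W_\O(R^\circ)/\xi^M$, high powers of $\pi$ are divisible by any given power of $[\varpi]$. So smallness of an element modulo $\xi^M$ is ensured by strict bounds on finitely many Teichm\"uller coefficients of a representative, and $\cX_\mu$ is open. The map $\sigma_m$ multiplies each coordinate by a multiple of $\pi^m$, which gives the last assertion.

A point of the tube is a $g\in X_\mu(R^\circ)$ whose reduction lies in $X_\lambda^\circ(\bar R)$. Using $H(R^\circ)$ we can make the reduction equal to $t_\lambda$. Then $f_i(g)/f_i(t_\mu)$ is primitive of degree $\beta_i$, and $u^-,u$ have small coordinates. So $g$ defines a point of $\cX_\mu$.

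Conversely, take small $u^-,u$ and a $\tau$ over $W_\O(R^\circ)[1/\xi]$ which reduces to $t_\lambda$. As $W_\O(R^\circ)/\xi^M$ has no $[\varpi]$-torsion, we have
$$W_\O(R^\circ)[1/\xi]\cap\B=W_\O(R^\circ).$$
Hence $u^-\tau u$ lies in the tube. The same equality shows that two points of the tube with the same image differ by a unique element of $H(R^\circ)$.
\end{proof}

\begin{prop}\label{propComparison}
Let $\cF$ be an equivariant perverse sheaf on $\overline C_{n_\mu}$, and put $\lambda_m=\mu+2m\eta-\beta$. The complex $R\Gamma_c(\cZ_\mu,\cF)[2|\beta|-\ell(n_\mu)]$ has no cohomology in negative degrees. Its $H^0$ is
$$\varinjlim_m\Hom\bigl(\Delta_{n_{\lambda_m}},\ \Delta_{t'_{m\eta}}*\cF*\Delta_{t_{m\eta}}\bigr),$$
taken over the $m$ with $\lambda_m$ dominant. The transition maps are injective.
\end{prop}

\begin{proof}
Suppose first that $\lambda=\mu-\beta$ is dominant. By Lemma \ref{lemTube}, proper descent and \eqref{eqnTube}, the complex $R\Gamma_c(\cX_\mu,\cF)$ is the totalization of the complexes $R\Gamma_{H^a\times X_\lambda^\circ}(H^a\times X_\mu,\cF)$, $a\ge0$. The schemes $H^a\times X_\mu$ are limits of smooth schemes over $\overline C_{n_\mu}$ with connected fibers. By (P2) each of these complexes therefore vanishes below degree $-\ell(n_\lambda)$, and in that degree its cohomology is $\Hom(\Delta_{n_\lambda},\cF)$. The same then holds for $R\Gamma_c(\cX_\mu,\cF)$. Now use \eqref{eqnConv} and the exhaustion of Lemma \ref{lemTube}.

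The transition maps are natural in $\cF$. They are bijective for $\cF=\Delta_{n_\lambda}$, whose pullback to $\cZ_\mu$ is supported at the point $t_\lambda$. So they are given by convolution, up to a nonzero scalar. The kernel of a nonzero map $\Delta_{n_\lambda}\to\cF$ is supported on the boundary of $C_{n_\lambda}$. After convolution it is still supported on the boundary, for reasons of dimension. By exactness the convolved map is nonzero.
\end{proof}

\subsection{The complex $\cK_\beta$}
If $\beta$ is a multiple of one $\alpha_i$, let $\Sigma'\subset S_\beta$ be the curve of divisors $\beta_i\cdot x$ with $x\in D_{F_i}$. Otherwise put $\Sigma'=\{0\}$. Let $\Sigma''$ be the union of $\{0\}$ and the remaining curves of $\Sigma$. We use the same letters for the preimages under finite covers of $S_\beta$.

\begin{prop}\label{propK}
\begin{enumerate}
\item $\cK_\beta\in\sT(S_\beta)$. Over the disjoint locus, $\cK_{\beta+\gamma}$ pulls back to $\cK_\beta\boxtimes\cK_\gamma$.
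\item Let $L\subset\tilde S_\beta$ be a line of $\Sigma$. Off the hyperplanes not containing $L$, the complex $q^*\cK_\beta$ agrees with its analogue for the split group $G_E$ over $E$ and some $\tilde\beta$ with $|\tilde\beta|=|\beta|$. This $\tilde\beta$ is a multiple of a simple coroot exactly when $L\subset\Sigma'$.
\item For $\beta\neq0$ the stalk $\cK_{\beta,0}$ lies in negative degrees. Moreover
$$\textstyle\sum_\beta\chi(\cK_{\beta,0})e^\beta=\prod_i(1-e^{\alpha_i}).$$
\item $\cK_\beta$ lies in perverse degrees $\ge0$.
\item For $\beta\ne0$ the map $H^0_0(\cJ_\beta)\to H^0_0(\cK_\beta)$ is zero.
\item If $\lambda=\nu+\nu'-\beta$ is dominant, $\Hom(\Delta_{n_\lambda},Q_{\nu,\nu'})$ embeds into $H^0_0(\cK_\beta)$.
\end{enumerate}
\end{prop}

\begin{proof}
For $\mu=0$ the elements $u^-,u$ have poles only along the divisor, so the factor $\pi$ can be omitted from $\xi$. The ring $\B$ of a disjoint sum is then a product, which gives the factorization in (1).

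For large $m$ the map $\sigma_m$ clears all poles on the fiber of $\cZ_0$ over $0$. So this fiber is the convolution fiber over $t_\lambda$, with $\lambda=2m\eta-\beta$. Hence $\cK_{\beta,0}$ is the stalk of $Q_{m\eta,m\eta}[-\ell(n_\lambda)]$ at $n_\lambda$. It lies in negative degrees if $\beta\neq0$, because $Q_{m\eta,m\eta}$ is a quotient of a standard sheaf. Lemma \ref{lemQ} gives $\sum_{\gamma\le\beta}\chi(\cK_{\gamma,0})=0$ for $\beta\ne0$. This proves (3).

For (2), change coordinates on $\tilde S_\beta$ by Galois automorphisms so that $L$ is the diagonal. On the open set in question, $\B$ equals the corresponding completion of $W_{\O_E}(R^\circ)[1/[\varpi]]$. So it is an $E$-algebra, over which $G$ splits. The factors of $\B\otimes_FF_i$ correspond to the absolute simple roots in the orbit $i$. Each point of the divisor lies in one factor, and $\tilde\beta$ is the sum of the corresponding coroots.

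To finish (1), it suffices by factorization to show that $q^*\cK_\beta$ is an iterated extension of shifted constant sheaves on each $L\setminus0\simeq D_E^\times$. As over $0$, the Zastava space is there a convolution fiber, now in the $B_{\mathrm{dR}}^+$-affine flag variety of $G_E$. Decompose into Iwahori cells and reduced words. The product of a cell $C_z$ with a simple cell $C_s$ maps isomorphically to $C_{zs}$ if $zs>z$. Otherwise it is, over each of $C_{zs}$ and $C_z$, a $\PP^1$-bundle with one or two sections removed. By induction only Tate twists of constant sheaves occur, and these are constant as $\zeta_p\in E$.

Apply Proposition \ref{propComparison} with $\mu=0$ to $\Delta_{w_0}\to M_{w_0}$. By Lemma \ref{lemT} it computes $R\Gamma_0(\cJ_\beta)\to R\Gamma_0(\cK_\beta)$ in degrees $\le0$. Both complexes vanish in negative degrees, and Lemma \ref{lemQ} gives (5). Applied to $Q_{\nu,\nu'}$, the proposition and \eqref{eqnConv} give (6).

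We prove (4) by induction on $\beta$. By factorization the negative perverse cohomology is supported on $\Sigma$. To see that it vanishes off $0$, we may assume by (2) that $E=F$. The lowest nonzero ${}^pH^m\cJ_\beta$ with $m<0$ would then contain $\F_{\Sigma\setminus0}[1]$, and hence $\F_0$. This contradicts $H^m_0(\cJ_\beta)=0$. So the negative perverse cohomology of $\cK_\beta$ is supported at $0$, and it vanishes because $H^m_0(\cK_\beta)=0$ for $m<0$.
\end{proof}

\section{The structure of $\cK_\beta$}\label{secStructure}

Put $\cP^n_\beta={}^pH^n\cK_\beta$ and $\cP_\beta=\cP^0_\beta$. The graded perverse sheaves $\cP^\bullet_\beta$ factorize as $\cK_\beta$ does.

\begin{thm}\label{thmStructure}
Let $\beta\neq0$.
\begin{enumerate}
\item For $n>0$ the stalk of $\cP^n_\beta$ at $0$ is zero.
\item $H^0_0(\cP_\beta)=0$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thmVanishing}]
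If $\lambda\not\le\nu+\nu'$, then $Q_{\nu,\nu'}$ is zero on $C_{n_\lambda}$. Otherwise combine Theorem \ref{thmStructure}(2) with Proposition \ref{propK}(4),(6).
\end{proof}

\begin{ex}
The following picture is not used in the proofs, but it shows what has to be excluded. For $\Sl_3$ and $\beta=\alpha_1+\alpha_2$, the fiber of the Zastava space is $\Gm^2$ off the diagonal and $\Gm\times\{y_1y_2=0\}$ on it. The extra component contributes to $H^3_c$ only in characteristic zero. If $\zeta_p\in F$, this gives $\cP_\beta$ the quotient $\F_{\Sigma\setminus0}[1]$, which contains $\F_0$. The obstruction to lifting this $\F_0$ to $\cP_\beta$ is the cycle class of the diagonal. For a ramified $\mathrm{SU}_3$ and $\beta=2\alpha$ the same happens along $\Sigma''$, while along $\Sigma'$ the geometry is that of $\Sl_2$.
\end{ex}

\subsection{The subsheaf generated by the open stratum}
Let $S^\circ\subset S_\beta$ be the complement of all hypersurfaces, and let $\cW_\beta\subset\cP_\beta$ be the image of $\cP_\beta\otimes\F_{S^\circ}$. Let $S'=\prod D_{F_i}^{\beta_i}$. Let $\Omega\subset S'$ be the open set where, for each $i$, the $\beta_i$ coordinates in $D_{F_i}$ are distinct. The composition factors of $\F_\Omega[|\beta|]$ are the shifted constant sheaves on partial diagonals. None of them is supported on $\Sigma''$ if $\beta\neq0$.

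\begin{lem}\label{lemW}
The pullback of $\cW_\beta$ to $S'$ is $\F_\Omega[|\beta|]$, and $\cW_\beta=\cP_\beta$ near $\Sigma'\setminus0$.
\end{lem}

\begin{proof}
Near $\Sigma'\setminus0$ we may assume that $G$ is split and $\beta=m\alpha_i$, by Proposition \ref{propK}(2). All $f_{i'}(g)$ with $i'\neq i$ are then units, so the Zastava space is that of $\Sl_2$. A point of it is the upper right entry of $g$, a unit modulo $\xi_i$. Order the points $x_1,\dots,x_m$ of the divisor and impose them one at a time. The $a$-th step is an $\A^1$-bundle with a section removed over $\{x_a\ne x_1,\dots,x_{a-1}\}$. It contributes either the constant sheaf of this open set in degree $1$, or a Tate sheaf in degree $2$. A product with $l$ Tate factors lies in perverse degree $l$. So $\cP_\beta$ pulls back to $\F_\Omega[m]$. This proves both assertions near $\Sigma'\setminus0$. It also shows that $\cP_\beta$ always has generic rank one.

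Suppose that $\beta$ is one simple coroot or the sum of two distinct ones. By Proposition \ref{propK}(3),(4) the stalk $\cK_{\beta,0}$ is nonzero in degree $-|\beta|$. This gives a nonzero map $\F_{S_\beta}[|\beta|]\to\cP_\beta$ with simple source, and its image is $\cW_\beta$. So the lemma holds for $|\beta|=1$. By Proposition \ref{propK}(2) it holds off $0$ for $|\beta|=2$.

For $|\beta|\ge2$, both sheaves on $S'$ are quotients of $\F_{S^\circ}[|\beta|]$. By factorization and induction they agree off a closed set $Z$, where $Z=\{0\}$ if $|\beta|=2$, and $Z=\Sigma''$ otherwise. The kernel of the map to $\F_\Omega[|\beta|]$ is $\F_{\Omega\setminus S^\circ}[|\beta|-1]$. It has no quotient supported on $Z$, because $\dim Z<|\beta|-1$. The sheaf $\F_\Omega[|\beta|]$ has no subobject supported on $Z$. So the two kernels coincide.
\end{proof}

Fix $i$. Put $T_\gamma=D_{F_i}\times S_\gamma$, with first coordinate $x$, and consider the addition maps
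$$a:T_\gamma\to S_{\gamma+\alpha_i},\qquad\iota:T_\delta\times S_{\gamma-\delta}\to T_\gamma .$$
We note that
\begin{equation}\label{eqnConstantSub}
\F_{\Sigma'}[1]\subset a^*\cW_{m\alpha_i}\qquad(m\ge1).
\end{equation}
Indeed, by the lemma $\cW_{m\alpha_i}$ is the extension by zero, from the divisors without multiple points, of the local system given by a character of the symmetric group. So $a^*\cW_{m\alpha_i}$ is the extension by zero of $\F_p[1]\boxtimes\cW_{(m-1)\alpha_i}$ from the locus where $x$ does not lie in the second divisor. Its map to the external product has kernel $a^*\cW_{(m-1)\alpha_i}$, placed on the complement of that locus. Now use induction on $m$.

\subsection{A filtration along one marked point}

\begin{lem}\label{lemFiltration}
Assume Theorem \ref{thmStructure} for all $0<\beta'<\beta$, and let $\gamma\ge0$ satisfy $\gamma+\alpha_i\le\beta$. Then part (1) of the theorem holds for $\gamma+\alpha_i$. Moreover $\cM_\gamma=a^*\cP_{\gamma+\alpha_i}$ has a finite filtration with graded pieces
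$$\iota_*(\cV\boxtimes\cP_{\gamma-\delta}),\qquad0\le\delta\le\gamma .$$
Here $\cV$ is a perverse sheaf on $T_\delta$ supported on $\Sigma$. Either its stalk at $0$ is zero, or $\delta$ is a multiple of $\alpha_i$ and $\cV=\F_{\Sigma'}[1]$.
\end{lem}

\begin{proof}
We treat all $\gamma$ and all perverse degrees together. Put $\cM^\bullet_\gamma=a^*\cP^\bullet_{\gamma+\alpha_i}$. Over the disjoint locus,
\begin{equation}\label{eqnModule}
\iota^*\cM^\bullet_\gamma\simeq\cM^\bullet_\delta\boxtimes\cP^\bullet_{\gamma-\delta}.
\end{equation}
Let $j$ be the inclusion of $\{x\ne0\}$. Let $Z_m\subset T_\gamma$ be the locus where at least $m$ points of the divisor have the same image in $D_F$ as $x$. Then $Z_m\setminus Z_{m+1}$ is the disjoint union, over $|\delta|=m$, of the disjoint loci in $\Sigma\times S_{\gamma-\delta}$.

\emph{Step 1: the filtration over $x\neq0$.}
For a perverse sheaf $\cN$ supported on $Z_m$, let $\cN'$ be its largest subobject supported on $Z_{m+1}$. Let $\cN/\cN''$ be the largest quotient of $\cN/\cN'$ supported there. Then $\cN''/\cN'$ has no subobject or quotient supported on $Z_{m+1}$. Start with $j^*\cM^\bullet_\gamma$ and $m=0$, and repeat the construction on $\cN'$ and $\cN/\cN''$ with $m+1$. This gives finite filtrations, indexed by the same set for all $\gamma$. By Lemma \ref{lemSub} they are compatible with \eqref{eqnModule}.

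Fix an index, with graded pieces $\cN_\gamma$ and associated integer $m$. For $|\delta|=m$ the sheaf $\cN_\delta$ is supported on $\Sigma$. By \eqref{eqnModule},
\begin{equation}\label{eqnPieces}
\cN_\gamma\simeq\bigoplus_{|\delta|=m}\iota_*(\cN_\delta\boxtimes\cP^\bullet_{\gamma-\delta})
\end{equation}
off $Z_{m+1}$. No product of two flats meeting $\{x\neq0\}$ lies in the non-disjoint locus. So the right side, like the left, has no subobject or quotient supported on $Z_{m+1}$. Both are thus the intermediate extension, and \eqref{eqnPieces} holds on all of $\{x\ne0\}$.

\emph{Step 2: extension over $x=0$.}
Apply $j_!$ and take images in $\cM^\bullet_\gamma$. This filters the image $\cM'_\gamma$ of $j_!j^*\cM^\bullet_\gamma$, again compatibly with \eqref{eqnModule}. The graded pieces $\cN_\gamma^+$ are quotients of $j_!\cN_\gamma$. For $|\delta|=m$ put $\cV_\delta^\bullet=\cN_\delta^+$. It is the quotient of $j_!\cN_\delta$ by a subobject $K_\delta$ supported at $0$, so its stalk at $0$ lies in degree $-1$.

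The subobject $\bigoplus\iota_*(K_\delta\boxtimes\cP^\bullet_{\gamma-\delta})$ of $j_!\cN_\gamma$ maps to zero in $\cN_\gamma^+$ off $Z_{m+1}$. By our assumption and Proposition \ref{propK}(3), the stalks at $0$ of all $\cP^n_{\beta'}$ with $0<\beta'<\beta$ lie in negative degrees. By factorization this subobject therefore has no quotient supported on $Z_{m+1}$. We obtain a surjection
$$h_\gamma:\bigoplus_{|\delta|=m}\iota_*(\cV_\delta^\bullet\boxtimes\cP^\bullet_{\gamma-\delta})\to\cN_\gamma^+ .$$

\emph{Step 3: the origin.}
We show by induction on $\gamma$ that all $h_\gamma$ are isomorphisms, that $\cM'_\gamma=\cM_\gamma^\bullet$, and that $\cM_\gamma^n$ and all $\cV^n_\gamma$ have zero stalk at $0$ for $n>0$.

Near any point of $\{x=0\}$ other than the origin we can apply \eqref{eqnModule} with some $\delta<\gamma$. There $\cM'_\gamma=\cM^\bullet_\gamma$, and $h_\gamma$ is a surjection between isomorphic objects of finite length. So $\cM^\bullet_\gamma/\cM'_\gamma$ and $\ker h_\gamma$ are supported at $0$.

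If $|\gamma|\le m$, then $h_\gamma$ is an isomorphism by definition. Let $|\gamma|>m$. In perverse degree $0$ the source has no subobject supported at $0$, by our assumption and Lemma \ref{lemSub}. So $h_\gamma$ is injective in that degree. In degree $n>0$ the source has zero stalk at $0$, by induction. So the stalk of the degree $n$ part of $\cN_\gamma^+$ is the degree $n$ part of $\ker h_\gamma$, placed in degree $-1$.

It follows that for $n>0$ the stalk of $\cM^n_\gamma$ at $0$ lies in degrees $-1$ and $0$. In degree $-1$ it is an iterated extension of these kernels and of the stalks of the $\cV_\gamma^n$. For every $n\ge0$, its part in degree $0$ is the degree $n$ part of $\cM_\gamma^\bullet/\cM'_\gamma$. The spectral sequence
$$E_2^{b,n}=H^b(\cM^n_{\gamma,0})\Rightarrow H^{b+n}(\cK_{\gamma+\alpha_i,0})$$
thus has no room for differentials. Its abutment lies in negative degrees, so all terms with $b+n\ge0$ vanish. This completes the induction. It also proves part (1) of the theorem for $\gamma+\alpha_i$.

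\emph{Step 4: the sheaves $\cV$.}
Restrict to perverse degree $0$. Let $v_\delta$ be the total dimension of the stalks at $0$ of all the $\cV_\delta^0$. Taking Euler characteristics at $0$ and using Proposition \ref{propK}(3), we get, in the range considered,
$$\prod_{i'\ne i}(1-e^{\alpha_{i'}})=\Bigl(\sum_\delta v_\delta e^\delta\Bigr)\prod_{i'}(1-e^{\alpha_{i'}}).$$
So $v_\delta=1$ if $\delta$ is a multiple of $\alpha_i$, and $v_\delta=0$ otherwise. In the first case $\cM_\delta$ contains the simple object $\F_{\Sigma'}[1]$, by \eqref{eqnConstantSub}. This embeds into a graded piece, which by Lemma \ref{lemSigma} is one of the $\cV^0_\delta$. The cokernel is supported on a curve, so the embedding is injective on stalks in degree $-1$. Since $v_\delta=1$, the cokernel and all other $\cV_\delta^0$ have zero stalk at $0$. Refining the filtration accordingly proves the lemma.
\end{proof}

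\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{thmStructure}]
We argue by induction on $\beta$. Choose $i$ with $\beta_i>0$ and put $\gamma=\beta-\alpha_i$. Part (1) is contained in Lemma \ref{lemFiltration}. For part (2) consider the exact sequence
\begin{equation}\label{eqnDescent}
0\to\cP_\beta\to a_*\cM_\gamma\to\cC\to0 .
\end{equation}
We make three observations.

(a) \emph{$H^0_\Sigma(\cM_\gamma)=0$.} For the graded pieces with $\delta<\gamma$ this is Lemma \ref{lemSigma}. For $\delta=\gamma$ the group is $H^0$ of the stalk of $\cV$ at $0$, which is zero.

(b) \emph{$H^{-1}_{\Sigma''}(\cC)=0$.} First let $\cN$ be any perverse sheaf with $\cN=j_!j^*\cN$, where $j$ is the inclusion of $\{x\ne0\}$. For a map $c:\F_{\Sigma''}[1]\to\cN$, the kernel of $j_!j^*c$ is a sum of components of $\F_{\Sigma''\setminus0}[1]$. It contains the diagonally embedded $\F_0$, so it is everything, and $c=0$. Thus $H^{-1}_{\Sigma''}(\cN)=0$. Together with Lemmas \ref{lemSigma} and \ref{lemFiltration}, this gives $H^{-1}_{\Sigma''}(\cM_{\gamma'})=0$ for all $\gamma'\le\gamma$.

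Now $a^*\cC=\cM_\gamma\otimes\cE$, where the stalk of $\cE$ at $(x,\mathfrak d)$ is the space of functions on $\operatorname{supp}(\mathfrak d_i)\setminus\{x\}$. Tensoring with $\cE$ amounts to marking a second point $x'$ of $\mathfrak d_i$, extending by zero from $x'\neq x$, and pushing forward. So it is t-exact, and we can test (b) on the graded pieces of $\cM_\gamma$. The pieces where $\cV$ has zero stalk are covered by the previous paragraph. A piece with $\cV=\F_{\Sigma'}[1]$ is $\F_p[1]\boxtimes\cP_{\gamma'}$ on the closed subspace $T_{\gamma'}$ of $T_\gamma$, where $\gamma'=\gamma-\delta$. If $\gamma'_i=0$, then $\cE$ vanishes there. Otherwise, separating the locus $x'=x$ gives an exact sequence
$$0\to\cM_{\gamma'-\alpha_i}\to(\F_p[1]\boxtimes\cP_{\gamma'})\otimes\cE\to\F_p[1]\boxtimes a_*a^*\cP_{\gamma'}\to0 .$$
Both ends have vanishing $H^{-1}_{\Sigma''}$, the right one by Lemma \ref{lemSigma}. This proves (b).

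(c) \emph{For $a_*\cM_\gamma$ and for $\cC$, every class in $H^{-1}_{\Sigma'\setminus0}$ extends uniquely to $H^{-1}_{\Sigma'}$.} Uniqueness holds because $H^{-1}_0$ vanishes on perverse sheaves. By Lemma \ref{lemW} the class comes from the corresponding sheaf formed with $\cW_\beta$ in place of $\cP_\beta$. That sheaf pulls back to a sum of copies of $\F_\Omega[|\beta|]$ on $S'$. So its $H^0_0$, which contains the obstruction to extending, is zero.

Let $u\in H^0_0(\cP_\beta)$, with image $\bar u\in H^0_\Sigma(\cP_\beta)$. By (a) and \eqref{eqnDescent}, $\bar u$ is the boundary of some $c\in H^{-1}_\Sigma(\cC)$. By (c) and (b), $c$ is supported on $\Sigma'$. Since $\bar u$ vanishes off $0$, the restriction of $c$ to $\Sigma'\setminus0$ lifts to $a_*\cM_\gamma$. By (c) this lift extends to a lift of $c$. Hence $\bar u=0$.

So $u$ is the boundary of a class in $H^{-1}_{\Sigma\setminus0}(\cP_\beta)$. In other words, it factors as
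$$\F_0\to\F_{\Sigma\setminus0}[1]\to\cP_\beta .$$
The divisors in $\Sigma\setminus0$ do not contain $0$, so the resulting map $\F_{\Sigma\setminus0}[1]\to\cK_\beta$ factors through $\cJ_\beta$. Thus $u$ lies in the image of $H^0_0(\cJ_\beta)\to H^0_0(\cK_\beta)=H^0_0(\cP_\beta)$. This image is zero by Proposition \ref{propK}(5).
\end{proof}

\end{document}
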